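\documentclass[11pt]{article}

\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}

\def\G{\Gamma}
\def\La{\Lambda}
\def\Om{\Omega}
\def\p{\partial}
\def\HH{\mathbb{H}}
\def\Z{\mathbb{Z}}
\def\T{\mathcal{T}}
\def\la{\langle}
\def\ra{\rangle}

\begin{document}

\title{Free subgroups of Kleinian groups lie in\\
surface subgroups and virtual fibers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{abstract}
In any co-compact Kleinian group, each finitely generated free subgroup
lies both in a quasi-Fuchsian surface subgroup and in a virtual fiber
subgroup. For non-uniform lattices in $PSL_2(\mathbb{C})$, we determine
which free subgroups lie in closed surface subgroups, and which lie in
virtual fibers.
\end{abstract}

\section{Introduction}

By the theorems of Kahn--Markovi\'c \cite{KM} and Agol \cite{A2,A3}, a
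co-compact Kleinian group contains both quasi-Fuchsian surface subgroups
and virtual fiber subgroups. We prove that a subgroup of either kind can be
made to contain any prescribed finitely generated free subgroup.

Lattices may have torsion, and may reverse orientation. A \textbf{surface
subgroup} is one isomorphic to the group of a closed orientable surface of
genus at least two. A \textbf{virtual fiber subgroup} of $\G$ is the group
of the fiber in a finite manifold cover of $\HH^3/\G$ which fibers over
the circle.

\begin{thm}\label{main}
Let $\G\subset Isom(\HH^3)$ be a lattice, and let $F\subset\G$ be a finitely
generated free subgroup without parabolic elements. (The last condition is
automatic if $\G$ is co-compact.) Then:\\
1. $F$ is contained in a quasi-Fuchsian surface subgroup of $\G$.\\
2. $F$ is contained in a virtual fiber subgroup of $\G$.
\end{thm}

When $F$ has parabolics there are obstructions, and we find all of them.
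Write $\La(F)$ for the limit set of $F$, and $\Om(F)=S^2-\La(F)$.

\begin{thm}\label{fiber}
Let $\G\subset Isom(\HH^3)$ be a lattice. A finitely generated subgroup $F$
is an infinite-index subgroup of a virtual fiber subgroup if and only if it
is free, and has a basis such that every parabolic element of $F$ is
conjugate in $F$ to a power of an orientation-preserving basis element.
\end{thm}

\begin{thm}\label{closed}
Let $\G\subset PSL_2(\mathbb{C})$ be a lattice. A free subgroup $F$ of finite
rank at least two lies in a surface subgroup if and only if there are a
compact orientable surface $\Sigma$ and an isomorphism $\pi_1\Sigma\to F$,
under which the components of $\p\Sigma$ are represented by disjoint simple
closed curves in $\Om(F)/F$.
\end{thm}

\noindent
\textit{Remarks:}\\
1. Masters \cite{M} found a surface subgroup containing $F$ when $\G$ is the
reflection group of a compact right-angled polyhedron. For general lattices,
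the closest result we know is that of Lafont, Rao and Sun \cite{LRS}. They
close up certain specially built, nearly Fuchsian free groups, and so obtain
a quasi-Fuchsian surface subgroup with any prescribed image in a finite
quotient of $\G$. That statement also follows by applying Theorem \ref{main}
to a Schottky subgroup with the prescribed image, though our surfaces are
not nearly geodesic.\\
\\
2. For $F=1$, Theorem \ref{fiber} is the virtual fibering theorem of Agol
and Wise \cite{A2,A3,W}, on whose work we rely. For cyclic $F$, it says that
every loop in an orientable finite-volume hyperbolic 3-manifold lifts, with
degree one, to a loop homotopic into a fiber of some finite cover. In
particular, every slope on every cusp is a boundary slope of a virtual fiber.
See Sun \cite{Su} for such slopes in the arithmetic case.\\
\\
3. The hypothesis on parabolics cannot be dropped from either part of
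Theorem \ref{main}. The fiber of a cusped bundle fails the condition of
Theorem \ref{closed}, and a cusped quasi-Fuchsian surface fails that of
Theorem \ref{fiber}.

\section{Outline of the proof}

A free subgroup $F$ without parabolics uniformizes a handlebody, which is
an $I$-bundle over a surface $\Sigma$. In \cite{M}, $\Sigma$ is closed up by
rings of mirrors along $\p\Sigma$. We have no reflections, so we cover
$\p\Sigma\subset\Om(F)/F$ instead by a necklace of small limit circles of
surface subgroups. Finite-index subgroups of these groups combine to give
a group with connected limit set, lying close to the necklace. A component
of its domain of discontinuity covers a closed surface, which we can cut
open and attach to $\Sigma$.

For virtual fibers, we put necklaces along meridians of the handlebody.
This gives a norm-minimizing surface $R$ in a finite cover, which every
non-trivial element of $F$ must cross, but with algebraic intersection
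number zero. We then run Agol's fibering argument, using only covers and
cohomology classes pulled back from quotients in which $F$ dies. Each such
quotient forces the guts of $R$ into its kernel. Because the guts carry no
part of $F$, a few well-chosen quotients remove them altogether.

\section{Proof: surface subgroups}

Fix a lattice $\G$. The words loxodromic and parabolic include
orientation-reversing isometries; a \textbf{translation} is an
orientation-preserving parabolic. We use the following results.

\begin{itemize}
\item[(T)] A finitely generated subgroup of $\G$ is geometrically finite,
unless it has a virtual fiber subgroup of finite index, in which case its
limit set is $S^2$ (\cite{A1,CG,C}).
\item[(S)] $\G$ has an orientation-preserving normal subgroup $\G_s$ of
finite index which is the group of a compact special cube complex, and all
finitely generated subgroups of $\G$ are separable (\cite{A3,W}). Each
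geometrically finite subgroup of $\G_s$ is a retract of a finite-index
subgroup of $\G_s$ (\cite{HW1,CDW}).
\item[(U)] Any two disjoint closed round disks in $S^2$ are separated by the
limit set of a quasi-Fuchsian surface subgroup of $\G_s$ (\cite{KM},
\cite[Theorem 1.1]{CF}).
\item[(I)] If $A,B\subset\G$ are torsion-free and geometrically finite, then
so is $A\cap B$. Any point of $\La(A)\cap\La(B)$ outside $\La(A\cap B)$ is
fixed by non-parallel translations, one in $A$ and one in $B$ (\cite{SS}).
\end{itemize}

The first two lemmas are forms of Klein--Maskit combination \cite{Mk}.

\begin{lem}\label{pingpong}
Let $B,A_1,\dots,A_m\subset\G$ be finitely generated and torsion-free. For
each $e$, let $J_e$ be a subgroup of $A_e\cap B$, let $U_e\subset S^2$ be a
non-empty $J_e$-invariant open set, and let $X_e=S^2-U_e$. Suppose that:\\
1. $aX_e\subset U_e$ for all $a\in A_e-J_e$.\\
2. The sets $bU_e$, for $1\le e\le m$ and $b\in B/J_e$, are pairwise disjoint,
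and the complement $Z$ of their union has an interior point in $\Om(B)$.\\
Then $L=\la B,A_1,\dots,A_m\ra$ is the amalgam of $B$ with the $A_e$ along
the $J_e$. It is geometrically finite, and
$int\,Z\cap\Om(B)\subset\Om(L)$. Every element of $L$ which is not conjugate
into a factor is loxodromic.
\end{lem}

\begin{proof}
An element of the abstract amalgam outside $B$ has the form
$l=b_0a_1b_1\cdots a_nb_n$, where $n\ge1$, $b_i\in B$,
$a_i\in A_{e_i}-J_{e_i}$, and $b_iU_{e_{i+1}}\ne U_{e_i}$ for $0<i<n$. The
last condition gives $b_iU_{e_{i+1}}\subset X_{e_i}$, so
\begin{equation}\label{pp}
l(b_n^{-1}X_{e_n})\subset b_0U_{e_1}.
\end{equation}
Thus $lZ\cap Z=\emptyset$. So the amalgam injects, and
$int\,Z\cap\Om(B)\subset\Om(L)$. By (T), $L$ is geometrically finite.
If $l$ is not conjugate into a factor, then after conjugation $b_n=1$ and
$b_0U_{e_1}\ne U_{e_n}$. Then $l$ maps the closed set $X_{e_n}$ into its own
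interior. A parabolic or an element of finite order cannot do this.
\end{proof}

\begin{lem}\label{cusp}
Let $H\subset\G$ be torsion-free and geometrically finite, and let $p$ be a
translation generating a maximal parabolic subgroup of $H$. Let $u\in\G$ be
a translation with the same fixed point, not parallel to $p$, and let
$K\subset\HH^3/\G$ be compact. For large $n$, the group $\la H,u^n\ra$ is
geometrically finite and equals $H*_{\la p\ra}\la p,u^n\ra$. Its cusps are
those of $H$, with $\la p\ra$ replaced by $\la p,u^n\ra$. Every element not
conjugate into a factor is loxodromic, and its axis does not project into $K$.
\end{lem}

\begin{proof}
Normalize so that $p(z)=z+1$ and $u(z)=z+\tau$. Rank-one parabolic points of
$H$ are doubly cusped. So for some $d$, the set
$X=\{|Im\,z|\ge d\}\cup\{\infty\}$ is disjoint from $hX$ for all
$h\in H-\la p\ra$. Apply Lemma \ref{pingpong} with $B=\la p,u^n\ra$, $A_1=H$
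and $U_1=S^2-X$. By (\ref{pp}), an element not conjugate into a factor has a
conjugate with one fixed point in $\overline{U}_1$ and the other in $bU_1$,
for some $b\in B-\la p\ra$. Its axis reaches height at least
$(n|Im\,\tau|-2d)/2$, which is far out in a cusp of $\G$.
\end{proof}

\begin{lem}\label{sep}
Let $I\subset A\subset\G$ be torsion-free and geometrically finite. Suppose
each parabolic fixed point of $I$ has the same rank in $I$ as in $A$. Let
$X\subset S^2$ be closed and $I$-invariant, with $X\cap\La(A)\subset\La(I)$.
Then:\\
1. $AX\cup\La(A)$ is closed.\\
2. Some finite-index subgroup $A'\subset A$ contains $I$ and satisfies
$aX\cap X=\emptyset$ for all $a\in A'-I$.
\end{lem}

\begin{proof}
Let $D$ be the Dirichlet domain of $I$ centered at $o\in\HH^3$. We claim that
$Ao\cap D$ has no accumulation point in $\La(I)$, and hence none in $X$.
The closure of $D$ contains no conical limit point of $I$. Any other limit
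point is parabolic; put it at $\infty$. Since $A$ is geometrically finite,
$Ao$ is covered by the $Stab_A(\infty)$-translates of a Euclidean bounded
set. By the rank hypothesis, the same is true for $Stab_I(\infty)$.
So $Ao\cap D$ is bounded, which proves the claim.

Given infinitely many cosets $a_nI$, choose $a_n$ with $a_n^{-1}o\in D$.
After passing to a subsequence, $a_n^{-1}o$ tends to a point outside $X$, and
so $a_n$ converges uniformly on $X$ to $\lim a_no\in\La(A)$. This proves 1.

If the $a_n$ minimize $d(o,a_no)$ in distinct double cosets $Ia_nI$, then
both $a_no$ and $a_n^{-1}o$ lie in $D$. So the limit is outside $X$, and
$a_nX\cap X=\emptyset$ for large $n$. Thus only finitely many double cosets
satisfy $aX\cap X\neq\emptyset$, and 2 follows from the separability of $I$.
\end{proof}

The next lemma replaces the mirrors of \cite{M}. Its first step is a version
of virtual amalgamation (\cite{Gi,BC}), with control of the limit set.

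\begin{lem}\label{necklace}
Let $J\subset\G$ be trivial or infinite cyclic, and orientation-preserving.
If $J$ is parabolic, assume $J\subset\G_s$. Let $c\subset\Om(J)$ be non-empty,
connected and $J$-invariant, with $c/J$ compact. Let $X\supset\La(J)$ be a
closed $J$-invariant set disjoint from $c$, and let $X^0$ be a $J$-invariant
component of $X-\La(J)$. Then there is a finitely generated, torsion-free
quasi-Fuchsian group $G$, with $J\subset G\subset J\G_s$, so that:\\
1. $\La(G)$ is a Jordan curve, with $\La(G)\cap X=\La(J)$. It bounds a
$G$-invariant open disk $\Delta$ which contains $X^0$ and misses $c$.\\
2. $gX\cap X=\emptyset$ for all $g\in G-J$.\\
3. Every parabolic of $G$ is conjugate in $\G_s$ into $J$. In particular,
$\Delta/G$ is closed unless $J$ is parabolic.
\end{lem}

\begin{proof}
Let $\mathcal{N}$ be the set of torsion-free, geometrically finite groups $N$,
with $J\subset N\subset J\G_s$ and $\La(N)\cap X=\La(J)$, all of whose
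parabolics are conjugate in $\G_s$ into $J$.\\
\\
\textbf{Step 1:} If $A,B\in\mathcal{N}$, then some member of $\mathcal{N}$
contains finite-index subgroups of both.\\

Let $I=A\cap B$. The cusp groups of $\G_s$ are abelian. So if $J$ is
parabolic, two $\G_s$-conjugates of $J$ with the same fixed point are equal.
Thus all cusps of $A$ and $B$ have rank one, and (I) gives
$\La(A)\cap\La(B)=\La(I)$. We may assume $\La(A)\ne\La(I)$, since otherwise
$I$ has finite index in $A$.

Working in the surface $\Om(J)/J$, enlarge $X$ to a closed $J$-invariant set
$X'$ which contains $X-\La(J)$ in its interior, and still meets
$\La(A)\cup\La(B)$ only in $\La(J)$. By Lemma \ref{sep}, applied to
$J\subset I$, the set $IX'\cup\La(I)$ is closed. Thus $\La(A)$ and
$\La(B)\cup IX'$ meet $\Om(I)$ in disjoint, relatively closed, $I$-invariant
sets. Working in $\Om(I)/I$, choose an $I$-invariant open neighborhood
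$U\subset\Om(I)$ of the first set, whose closure misses the second.

Apply Lemma \ref{sep} to $I\subset A$ with the set $S^2-U$, and to
$I\subset B$ with the set $\overline{U}\cup IX'\cup\La(I)$. We obtain
finite-index subgroups $A'$ and $B'$ containing $I$, which satisfy the
hypotheses of Lemma \ref{pingpong} with $J_1=I$, $U_1=U$ and $Z\supset X'$.
Hence $\la A',B'\ra\in\mathcal{N}$.\\
\\
\textbf{Step 2:} The necklace.\\

Each $x\in c$ lies in an open round disk $U$, whose closure is disjoint from
$X$ and from its own translates by $J-\{1\}$. By (U), there is a
quasi-Fuchsian surface subgroup $S\subset\G_s$ whose limit set bounds an open
disk $E$, with $x\in E$ and $\overline{E}\subset U$. By Lemmas \ref{sep} and
\ref{pingpong}, $J$ and a finite-index subgroup of $S$ generate a member
of $\mathcal{N}$.

Choose a minimal finite family $E_1,\dots,E_n$ of such disks whose
$J$-translates cover $c$, and let $S_1,\dots,S_n$ be the corresponding groups.
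No translate contains another, and all miss $X$. So the boundaries of two
overlapping translates meet. Since $c$ is connected, the set
$C=J(\p E_1\cup\dots\cup\p E_n)$ is connected.

By Step 1, some $N\in\mathcal{N}$ contains a finite-index subgroup of every
$S_i$. We may assume that $N$ is generated by these subgroups and $J$. Each
generator takes $C$ to a set meeting $C$. So $NC$ is a connected, dense subset
of $\La(N)$. It contains no parabolic fixed point, since its points are
conical limit points.\\
\\
\textbf{Step 3:} The surface.\\

Let $\Delta$ be the component of $\Om(N)$ containing $X^0$, and let
$G\supset J$ be its stabilizer in $N$. Since $\La(N)$ is connected, $\Delta$
is simply connected. By the Ahlfors Finiteness Theorem, $G$ is finitely
generated and $\La(G)=\p\Delta$. As $\Delta$ meets $X$ and misses $C$, it
misses all the $J$-translates of the $E_i$. So $\Delta$ misses $c$, and
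$\Om(G)\neq\Delta$.

Suppose $G$ had an accidental parabolic. Its axis in $\Delta$, together with
its fixed point, would form a Jordan curve missing $NC$ and having limit
points on both sides. This is impossible, since $NC$ is connected and dense
in $\La(N)$. A finitely generated Kleinian group with a simply connected
invariant component $\Delta\ne\Om(G)$, and no accidental parabolics, is
quasi-Fuchsian (\cite[Chapter IX]{Mk}). This gives 1 and 3. Finally, by Lemma
\ref{sep}, a finite-index subgroup of $G$ containing $J$ satisfies 2.
\end{proof}

\begin{lem}\label{extend}
Let $F\subset\G$ be isomorphic to $\pi_1\Sigma$, where $\Sigma$ is compact and
orientable, with $\chi(\Sigma)<0$ and $\p\Sigma\neq\emptyset$. Suppose the
components of $\p\Sigma$ are represented by disjoint, two-sided simple closed
curves in $\Om(F)/F$. Then $F$ lies in a geometrically finite surface
subgroup, which has no parabolics if $F$ has none.
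\end{lem}

\begin{proof}
Choose a lift $c_e\subset\Om(F)$ of each curve. Its stabilizer
$J_e=\la\alpha_e\ra$ preserves orientation. Choose annular neighborhoods of
the curves with disjoint closures, let $U_e\supset c_e$ be their lifts, and
let $X_e=S^2-U_e$.

Suppose $\alpha_e$ is loxodromic. Then $X_e-\La(J_e)$ is connected, being
the preimage of an annulus in the torus $\Om(J_e)/J_e$ whose core represents
$\alpha_e$. Lemma \ref{necklace} gives a group $G_e$ and a closed orientable
surface $S_e=\Delta_e/G_e$. By part 2 of that lemma, the annulus embeds in
$S_e$. So $\alpha_e$ is represented by a simple closed curve in $S_e$.
Amalgamate all these groups $G_e$ with $F$, using Lemma \ref{pingpong}.

The parabolic $\alpha_e$ generate distinct cusp groups of the result.
By Lemma \ref{cusp}, we may amalgamate a group
$\la\alpha_e,u_e\ra\cong\Z^2$ along each of them; in this case let $S_e$ be a
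torus. We now have a geometrically finite group $L\subset\G$, which has no
parabolics if $F$ has none. It is the fundamental group of the complex $Y$
formed by attaching the $e$-th boundary curve of $\Sigma$ to the simple
closed curve $\alpha_e\subset S_e$, for each $e$.

Cut each $S_e$ along $\alpha_e$. Take two oppositely oriented copies of
$\Sigma$, and glue one side of each cut to each copy, respecting orientations.
(For a torus, this is the usual tubing; see \cite{CL}.) The result is a closed
oriented surface which maps to $Y$. Give $\Sigma$ and the $S_e$ hyperbolic or
flat metrics in which the gluing curves are geodesics of length one. Then $Y$
is non-positively curved, and the map is a local isometric embedding, hence
$\pi_1$-injective on each component. A component containing a copy of
$\Sigma$ gives the required subgroup.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}, part 1]
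By (T), $F$ is convex co-compact. Lemma \ref{pingpong} lets us add a free
generator to $F$, namely a high power of a loxodromic whose fixed points lie
in a small disk in $\Om(F)$. So we may assume that $F$ has rank $2h>0$.
The manifold $(\HH^3\cup\Om(F))/F$ is a handlebody, possibly non-orientable
(\cite[Chapter 5]{He}). A handlebody is determined by its genus and
orientability, so this one is an $I$-bundle over the orientable surface
$\Sigma$ of genus $h$ with one boundary curve. The bundle is trivial over
$\p\Sigma$, which is a product of commutators. Thus $\p\Sigma$ is a two-sided
simple closed curve in $\Om(F)/F$. Lemma \ref{extend} gives a convex
co-compact, hence quasi-Fuchsian, surface subgroup containing $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{closed}]
The condition is sufficient by Lemma \ref{extend}. If $F$ has no parabolics,
the condition always holds, since an orientable handlebody is a product
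$\Sigma\times I$.

Suppose then that $F$ has parabolics and lies in a surface subgroup
$G\cong\pi_1S$. The virtual fiber subgroups of $\G$ are free, so $G$ is
geometrically finite by (T). As $G$ is not a lattice, $\Om(G)\ne\emptyset$,
and so $F$ is geometrically finite too. A relative compact core of $\HH^3/G$
is a product $S\times I$, whose parabolic locus is a union of annuli in
$S\times\p I$. Its preimage in $\HH^3/F$ is $S_F\times I$, for a cover $S_F$
of $S$. The compact lifts of the annuli correspond to the cusps of $F$. Choose
a compact core $\Sigma\subset S_F$ so that these lifts lie in
$int\,\Sigma\times\p I$. Then $\Sigma\times I$ is a relative compact core of
$\HH^3/F$, and $\p\Sigma\times\{1/2\}$ misses its parabolic locus. By the
uniqueness of relative compact cores (see \cite[Chapter 7]{CM}), the complement
of this locus in $\p(\Sigma\times I)$ may be identified with $\Om(F)/F$.
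\end{proof}

\section{Proof: virtual fibers}

It remains to prove Theorem \ref{fiber}, which contains part 2 of Theorem
\ref{main}.

Necessity is easy. The parabolics in the group of a fiber $S$ are its
peripheral elements, and these preserve orientation. A finitely generated
subgroup of infinite index is the group of a compact core $\Sigma$ of an
infinite cover of $S$. At least one component of $\p\Sigma$ does not cover
a component of $\p S$, so those which do represent part of a basis.

From now on, $F$ is a free group with a basis $f_1,\dots,f_g$ as in the
theorem, in which the parabolic elements are $f_1,\dots,f_k$. We may assume
$g\geq1$. The group of a fiber has no free splitting relative to its boundary,
so $F$ is geometrically finite by (T).

Let $\HH_0$ be the complement in $\HH^3$ of a $\G$-invariant family of small,
disjoint open horoballs, one at each parabolic fixed point. If $M$ is a
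manifold, $M^+$ denotes $M$ when $M$ is orientable, and its orientable double
cover otherwise.

A group $Q$ is \textbf{RFRS} if it has finite-index normal subgroups
$Q=Q_0\supset Q_1\supset\cdots$ with trivial intersection, so that each map
$Q_i\to Q_i/Q_{i+1}$ factors through $H_1(Q_i;\Z)/torsion$. This property
passes to subgroups, and right-angled Artin groups are virtually RFRS
\cite{A2}. The class of subgroups of right-angled Artin groups is closed under
free and direct products. It contains $\G_s$ (\cite{HW1}) and the groups of
all compact orientable surfaces (\cite{CW}).

A properly embedded, co-oriented surface with components $T_e$ in a
3-manifold $M$ defines a \textbf{crossing homomorphism}, from $\pi_1M$ to the
free group on letters $x_e$. It records $x_e^{\pm1}$ each time a loop
crosses $T_e$.

\begin{lem}\label{start}
There are a torsion-free subgroup $\G_0\subset\G$ of finite index, containing
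$F$, and a properly embedded, co-oriented surface $R$ in $M_0=\HH_0/\G_0$, so
that:\\
1. Each component $T_e$ of $R$ is $\pi_1$-injective, its group $G_e$ is
quasi-Fuchsian, and its boundary curves correspond bijectively to the cusps
of $G_e$.\\
2. The crossing homomorphism $\theta$ of $R$ is injective on $F$, and the
class $\phi_0\in H^1(M_0;\Z)$ dual to $R$ vanishes on $F$.\\
3. Some homomorphism $\rho_0$ from $\G_0$ to a virtually RFRS group kills $F$
and is injective on each $G_e$.\\
4. The preimage $R^+$ of $R$ in $M_0^+$ minimizes the Thurston norm.
\end{lem}

\begin{proof}
\textbf{Step 1:} Meridians.\\

By Lemma \ref{cusp}, there are translations $q_1,\dots,q_k\in\G_s$ so that
$$B=\la F,q_1,\dots,q_k\ra
 =\la f_1,q_1\ra*\dots*\la f_k,q_k\ra*\la f_{k+1},\dots,f_g\ra$$
is geometrically finite, with exactly $k$ cusps, all of rank two. Let $W$ be
the compact manifold obtained by removing cusp neighborhoods from
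$(\HH^3\cup\Om(B))/B$. Compress $\p W$ as much as possible. By the uniqueness
of free product decompositions, the compressing disks cut $W$ into balls and
$k$ copies of $T^2\times I$, one for each cusp. In the $i$-th copy, choose a
vertical annulus of slope $q_i$ which misses the disks.

Replace each disk and annulus by two parallel copies with opposite
co-orientations, and call the resulting surfaces $D_e$. Let $\theta_W$ be their
crossing homomorphism. Every word $\theta_W(b)$ has total exponent zero. The
kernel of $\theta_W$ is normally generated by the groups of the complementary
pieces, so it is the normal closure of the $q_i$. Thus $\theta_W$ is injective
on $F$.

Each $D_e$ meets $\Om(B)/B$ in one curve. Choose a lift $c_e\subset\Om(B)$
whose stabilizer $J_e$ is trivial for a disk, and is $\la q_i\ra$ for an
annulus. As before, let $U_e\supset c_e$ be lifts of annular neighborhoods
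with disjoint closures. Then $X_e=S^2-U_e$ is a union of two closed disks
$X_e^\pm$, which meet only in $\La(J_e)$. Lemma \ref{necklace} gives a
quasi-Fuchsian group $G_e$, with $J_e\subset G_e\subset\G_s$, whose limit set
$\La_e\subset U_e\cup\La(J_e)$ separates the interiors of these disks. Let
$\Delta_e$ be the side of $\La_e$ containing $int\,X_e^+$. By Lemma
\ref{pingpong}, $B$ and the $G_e$ generate their amalgam $L$. Let $Z$ be as
in that lemma.

Let $l\in L-BG_{e'}$. After multiplying on the right by an element of
$G_{e'}$, we may write $l=b_0a_1\cdots a_nb_n$ as in Lemma \ref{pingpong},
with $b_nU_{e'}\neq U_{e_n}$. Then $b_1a_2\cdots b_nU_{e'}$ is a connected
open subset of $X_{e_1}$, so it lies in one of the disks $X_{e_1}^\pm$.
Taking closures, we find that, for one choice of sign,
\begin{equation}\label{small}
l\La_{e'}\subset b_0a_1X_{e_1}^\pm\subset b_0U_{e_1}.
\end{equation}
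This has two consequences for the circles $l\La_{e'}$, where $l\in L/G_{e'}$.
\begin{itemize}
\item[(a)] Each one, other than $\La_e$ itself, lies in a $G_e$-translate of
$X_e^+$ or of $X_e^-$.
\item[(b)] Each one with $l\notin BG_{e'}$ lies in a closed disk missing $Z$,
and so separates no two points of $Z$.
\end{itemize}
\textbf{Step 2:} Disjoint surfaces in $M_L=\HH_0/L$.\\

Let $h_e(x)\in(0,1)$ be the visual measure of $\Delta_e$ seen from
$x\in\HH^3$. The set $\{1/3\le h_e\le2/3\}$ lies within a bounded distance of
the convex hull of $\La_e$. So, if the horoballs are small enough, it meets
only those based at parabolic points of $G_e$, and its intersection with
$\HH_0$ is compact modulo $G_e$.

By (a), given two of our circles, a side of one lies in a side of the other,
and the difference has interior. The circles have measure zero. Therefore the
sets $l\{h_e=1/2\}$, for all $e$ and all $l\in L/G_e$, are pairwise disjoint.
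So the compact sets $(\{h_e=1/2\}\cap\HH_0)/G_e$ embed disjointly in $M_L$.
The same is then true of small neighborhoods, and hence of the level surfaces
for a generic value close to $1/2$.

Compress the union of these level surfaces in $M_L$ until all components are
$\pi_1$-injective. With its cusps removed, $\HH^3/G_e$ is a product
$T\times\mathbb{R}$, for a compact surface $T$. The $e$-th level surface
separates the two ends of this product, so it generates
$H_2(T\times\mathbb{R},\p T\times\mathbb{R})\cong\Z$. The compressions lift,
and preserve this class. Choose a component $T_e$ with non-zero class. Being
connected and embedded, it has class $\pm1$. So $T_e\to T$ is a
$\pi_1$-injective map of degree $\pm1$, and is therefore homotopic to a
homeomorphism. In particular $\pi_1T_e=G_e$. Let $R=\bigcup T_e$, with $T_e$
co-oriented in the same sense as $D_e$, and let $\theta$ be its crossing
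homomorphism.

Extend $R$ out the cusps. Its lifts to $\HH^3$ are disjoint planes, bounded
by the circles $l\La_e$, and lying within a bounded distance of the convex
hull of $\La(L)$. Take a base point close to a point
$z\in int\,Z\cap\Om(B)\subset\Om(L)$. For $b\in B$, the word $\theta(b)$
lists, in order, the circles separating $z$ from $bz$. By (b), only
$B$-translates of the $\La_e$ occur. These separate the orbit $Bz$, and one
another, just as the $B$-translates of the curves $c_e\cup\La(J_e)$ do. Hence
$\theta=\theta_W$ on $B$.

Since $\theta$ kills each $G_e$, it follows that the kernel of $\theta$ in $L$
is the normal closure of the $G_e$. In particular, every loop in $M_L-R$
represents an element of $L_s=L\cap\G_s$.\\
\\
\textbf{Step 3:} A finite cover which retracts to $L$.\\

Let $K\subset M_L$ be a compact connected submanifold which contains a
neighborhood of $R$, with $\pi_1K\to L$ onto. Let $K_s$ be its preimage in
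$\HH_0/L_s$. By (S) and Scott's criterion \cite{Sc}, there is a finite-index
subgroup $\G'\subset\G_s$, retracting onto $L_s$, so that $K_s$ embeds in
$M'=\HH_0/\G'$. Since $\HH_0$ is contractible, the retraction is induced by a
map $M'\to\HH_0/L_s$ which is the inclusion on $K_s$. Compose this with the
projection to $M_L$.

By Step 2, the covering $K_s\to K$ is trivial over $K-R$. So we can cut $K_s$
along the preimage of $R$, and reglue it to form disjoint copies of $K$.
Perform the same operation on $M'$. We only identify points which lie over
the same point of $R$. So the result is still a finite manifold cover of
$\HH_0/\G$, and it still maps to $M_L$.

Let $M_0=\HH_0/\G_0$ be a component containing a copy of $K$. Then
$L\subset\G_0$, and the map to $M_L$ induces a retraction $r:\G_0\to L$.
After passing to a subgroup of index at most two, which contains $L$, we may
assume that $r$ preserves the orientation character. We now regard
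$R\subset K$ as a surface in $M_0$. Statements 1 and 2 follow from Steps 1
and 2.

Let $\rho_0$ be $r$ followed by the quotient map which kills $F$. Its target
is the free product of the groups $G_e$ coming from disks, and the groups
$G_e*_{\la q_i\ra}G_{e'}$ coming from pairs of annuli. Each of the latter is
the group of two orientable surfaces glued along a boundary curve. This
proves 3.\\
\\
\textbf{Step 4:} The Thurston norm.\\

Define $\eta:L\to Isom(\HH^2)$ as follows. Send each $q_i$ to an
orientation-preserving hyperbolic element. Send each $f_j$ to the identity or
to a reflection, according as $f_j$ preserves or reverses orientation. The
$G_e$-invariant lift of $T_e$ is oriented by its co-orientation and the
orientation of $\HH^3$. On $G_e$, let $\eta$ be the holonomy of a hyperbolic
structure with geodesic boundary on this oriented surface. If
$J_e=\la q_i\ra$, choose the holonomy to take the prescribed value on $q_i$.
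Since $L$ is an amalgam, this defines $\eta$, and $\eta r$ preserves the
orientation character.

Thus $\eta r$ maps $\pi_1M_0^+$ into $PSL_2(\mathbb{R})$. On each component
of $R^+$ it is the holonomy of a positively oriented hyperbolic structure,
because an orientation-reversing element of $\G_0$ reverses the orientations
of both the surface and $\HH^2$.

Pull back the bounded Euler class to $M_0^+$. As $\p M_0^+$ consists of tori,
it lifts uniquely to $H^2_b(M_0^+,\p M_0^+;\mathbb{R})$, and so defines a
linear function on $H_2(M_0^+,\p M_0^+)$. The value of this function on a
properly embedded surface $S$ is the Toledo invariant of $\eta r$ on $S$.
By the Milnor--Wood inequality, this is at most $\chi_-(S)$, with equality
for the holonomy of a positively oriented hyperbolic structure (see
\cite{BIW} for surfaces with boundary). Hence $\chi_-(S)\ge\chi_-(R^+)$
whenever $S$ is homologous to $R^+$.
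\end{proof}

Let $\T$ be the tree dual to the preimage of $R$ in $\HH_0$. Its edge
stabilizers in $\G_0$ are the conjugates of the $G_e$, and its vertex
stabilizers lie in $ker\,\theta$. The next lemma supplies more quotients in
which $F$ dies.

\begin{lem}\label{quotient}
Let $H_1,\dots,H_n\subset\G_0$ be subgroups, each either convex co-compact or
maximal parabolic in $\G_0$. Suppose each $H_i$ fixes a vertex of $\T$ and
meets every edge stabilizer trivially. Then there are a finite-index subgroup
$\G'\subset\G_0$ containing $F$, and a homomorphism $\rho$ from $\G'$ to a
virtually RFRS group, which kills $F$ and is injective on
$\G'\cap\gamma H_i\gamma^{-1}$ for all $i$ and all $\gamma\in\G_0$.
\end{lem}

\begin{proof}
By taking products, it is enough to treat one group $H$.

Using Lemma \ref{cusp} repeatedly, enlarge $G_e$ to a geometrically finite
group $G_e^*\subset\G_0$ with no rank-one cusps. We can arrange that $G_e^*$
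still meets all $\G_0$-conjugates of $H$ trivially. If $H$ is convex
co-compact, take the compact set in that lemma to be the image of its convex
core. If $H$ is parabolic, note that no new $\G_0$-orbit of parabolic fixed
points is introduced.

The group $\Pi=\G_0\cap\G_s$ is the group of a compact special cube complex.
Its geometrically finite subgroups without rank-one cusps are
\textit{convex}, that is, they act co-compactly on convex subcomplexes of the
universal cover \cite{SW}. We use the following result of Shepherd
\cite[Lemma 7.2]{Sh}, which extends work of Haglund and Wise \cite{HW2}.
\begin{quote}
Let $P_0,\dots,P_m$ be convex subgroups of $\Pi$, and suppose that $P_0$ meets
all conjugates of $P_1,\dots,P_m$ trivially. Then there are a finite-index
subgroup $\Pi'$ and a homomorphism $\Pi'\to P_0$, which is the identity on
$\Pi'\cap P_0$, and kills the intersection of $\Pi'$ with every conjugate of
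$P_1,\dots,P_m$.
\end{quote}
Take $P_0=\Pi\cap H$, and let the other $P_j$ represent the finitely many
$\Pi$-conjugacy classes of the groups $\Pi\cap\gamma G_e^*\gamma^{-1}$,
$\gamma\in\G_0$. Shrink $\Pi'$ so that it is normal in $\G_0$. Precompose the
homomorphism with conjugation by coset representatives for $\G_0/\Pi'$, and
take the product. This gives a homomorphism $\pi:\Pi'\to Q$, where $Q$ is a
finite power of $P_0$, and so is residually finite and virtually RFRS.
The kernel of $\pi$ is normal in $\G_0$. It contains the intersection of
$\Pi'$ with each edge stabilizer, and meets each conjugate of $H$ trivially.

We must now bring $F$ into the domain. By M. Hall's theorem, $\theta(F)$ is a
retract of a finite-index subgroup of the free group on the $x_e$. Since
$\theta$ is injective on $F$, there is a retraction $\sigma$, from a
finite-index subgroup of $\G_0$ onto $F$, whose kernel contains all vertex
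stabilizers. The group $\G''=(\Pi'\cap ker\,\sigma)F$ has finite index in
$\G_0$, and all of its vertex stabilizers lie in $\Pi'$.

In the finite graph of groups $\T/\G''$, replace each vertex group by its
image under $\pi$, and each edge group by the trivial group. We obtain a
quotient $\overline{\G}$ of $\G''$, which acts on a tree $\overline{\T}$ with
trivial edge stabilizers. It is a free product of residually finite groups,
so it is residually finite. The map $\sigma$ factors through $\overline{\G}$
and kills the vertex groups. So $F$ embeds in $\overline{\G}$, acts freely on
$\overline{\T}$, and, being a retract, is separable.

Let $Y$ be the quotient by $F$ of its minimal subtree in $\overline{\T}$.
This is a finite graph. By separability, and the triviality of the edge
stabilizers, there is a finite-index subgroup $\overline{\G}'\supset F$ so that
$Y\to\overline{\T}/\overline{\G}'$ is injective on edges. Let $y_1,\dots,y_g$
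be the edges of $Y$ outside a maximal tree.

As usual, $\overline{\G}'$ lies in the free product of the vertex groups of
$\overline{\T}/\overline{\G}'$ and the free group on its edges. In this free
product, $F$ has a basis whose $j$-th element involves the letter $y_j$
exactly once, and involves no other $y_i$. Map the free product to $Q$ by
embedding each vertex group, sending the edges other than the $y_j$ to $1$,
and solving for the image of $y_j$ so that the $j$-th basis element dies.
Let $\G'$ be the preimage of $\overline{\G}'$, and let $\rho:\G'\to Q$ be the
resulting map. It kills $F$. Each group $\G'\cap\gamma H\gamma^{-1}$ injects
into a vertex stabilizer of $\overline{\G}'$, and hence into $Q$.
\end{proof}

The last ingredient is Agol's fibering argument \cite{A2}, in the form given
by Friedl and Kitayama \cite{FK}. Let $N$ be a closed, oriented, irreducible
3-manifold. Call an oriented surface $S\subset N$ \textbf{taut} if it
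minimizes the Thurston norm in a non-zero class, and no component is a sphere
or bounds a solid torus. We take $S$ together with a family, possibly empty,
of disjoint product disks and annuli in the sutured manifold obtained by
cutting $N$ along $S$. The pieces cut out by this family which are not products
are the \textbf{guts} of $S$. The conjugates of their fundamental groups are
the \textbf{gut groups}. The following facts are from
\cite[Sections 3 and 4]{FK}.

\begin{itemize}
\item[(G1)] Guts are $\pi_1$-injective, and are not simply connected. If $S$
has no guts, then its dual class is fibered.
\item[(G2)] The preimage of $S$ in a finite cover is taut, and its guts are
the components of the preimages of the guts of $S$.
\item[(G3)] There is a complexity $\mu$ of sutured manifolds, with values in a
well-ordered set, with the following property. Let $S$ be dual to $\phi$, and
let $\psi\in H^1(N;\Z)$. Then for some $m\ge1$ there is a taut surface $S'$
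dual to $m\phi+\psi$, each of whose guts $Y'$ lies in a gut $Y$ of $S$.
Moreover, either $\mu(Y')<\mu(Y)$, or else $\psi$ vanishes on $Y$ and $Y'$ is
a copy of $Y$ with the same fundamental group.
\end{itemize}

In (G3), $S'$ is the double-curve sum of \cite[Proposition 4.1]{FK}, and $\mu$
is Gabai's complexity \cite{Ga}. The new guts come from taut decompositions of
the old ones along surfaces dual to $\psi$, and such a decomposition lowers
$\mu$ unless the surface is boundary-parallel. The argument is usually applied
when $\pi_1N$ is RFRS. We need it for a quotient.

\begin{lem}\label{guts}
Let $S\subset N$ be taut and dual to $\phi$, and let $\rho$ map $\pi_1N$ onto
a virtually RFRS group $Q$. Then there are a finite-index subgroup
$Q'\subset Q$, a class $\psi\in H^1(Q';\Z)$, an integer $m\ge1$, and a taut
surface $S'$ dual to $m\phi+\psi\rho$ in the cover corresponding to
$\rho^{-1}(Q')$, so that each gut group of $S'$ lies both in $ker\,\rho$ and
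in a gut group of $S$.
\end{lem}

\begin{proof}
By (G2), we may assume that $Q$ is RFRS, with chain $Q_i$. Let $N_i$ be the
cover corresponding to $\rho^{-1}(Q_i)$. Given a taut surface in $N_i$, call a
gut \textbf{visible} if its group has non-zero image in
$H_1(Q_i;\mathbb{Q})$. Apply (G3) with a class pulled back from $Q_i$ which is
non-zero on every visible gut. A gut inside an invisible gut is invisible, so
the largest complexity of a visible gut goes down. After finitely many
repetitions, no gut is visible. Then lift the surface to $N_{i+1}$. By the
RFRS condition, every gut lifts homeomorphically. Starting with
$S\subset N_0$, continue in this way indefinitely.

The guts which appear, and whose groups are not in $ker\,\rho$, form a finite
union of finitely branching trees, in which each gut is joined to the one it
came from. Along an infinite branch, the complexity would eventually be
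constant. From then on, the groups would all be conjugate in $\pi_1N$ to a
single group $H$. Since the $Q_i$ are normal, we would have
$\rho(H)\subset\bigcap Q_i=1$, a contradiction. By K\"onig's Lemma the trees
are finite. So after finitely many steps all gut groups lie in $ker\,\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fiber}]
Let $M_0$ and $R$ be as in Lemma \ref{start}. Let $N=M_0^+$ if $M_0$ is
closed, and otherwise let $N$ be the double of $M_0^+$. Let
$\kappa:\pi_1N\to\G_0$ be induced by the natural map $N\to M_0$. The Thurston
norm is additive under cutting along incompressible tori
(\cite[Proposition 3.5]{EN}). So the preimage of $R$ in $N$ is a taut surface
dual to $\phi_0\kappa$.

We consider triples $(\G',\phi,S)$, where $\G'\subset\G_0$ is a finite-index
subgroup containing $F$, the map $\phi:\G'\to\Z$ kills $F$, and $S$ is a taut
surface dual to $\phi\kappa$ in the cover of $N$ corresponding to
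$\kappa^{-1}(\G')$. Call the images under $\kappa$ of the gut groups the
\textbf{obstructions} of the triple. They are finitely generated, and fall
into finitely many conjugacy classes. We begin with the triple given by $R$,
whose obstructions fix vertices of $\T$.

Suppose $\rho$ maps a finite-index subgroup of $\G_0$, containing $F$, to a
virtually RFRS group, and kills $F$. Intersect its domain with $\G'$, lift $S$,
and apply Lemma \ref{guts} to $\rho\kappa$. The group $\rho^{-1}(Q')$ contains
$F$, and $m\phi+\psi\rho$ kills $F$. So we get a new triple, each of whose
obstructions lies both in $ker\,\rho$ and in an old obstruction. We do this
three times.

First, use the map $\rho_0$ of Lemma \ref{start}. After this, the obstructions
meet all edge stabilizers of $\T$ trivially. They are therefore geometrically
finite, by (T). Indeed, a virtual fiber subgroup contains the commutator
subgroup of a finite-index subgroup of $\G$, and so meets $G_e$ non-trivially.

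Second, apply Lemma \ref{quotient} to the groups of those components of
$\p M_0$ which miss $R$, and use the resulting map. We claim that the
obstructions now contain no parabolics. Otherwise, one of them contains a
translation $t$, which must preserve a horosphere of $\p\HH_0$ meeting the
preimage of $R$. The intersection is a family of parallel lines, which belong
to distinct lifts of the $T_e$, by part 1 of Lemma \ref{start}. So $t$
preserves a line in $\T$, and preserves its direction. Since $t$ fixes a vertex
of $\T$, it fixes this line pointwise, contrary to the previous paragraph.

The obstructions are now convex co-compact. Third, apply Lemma \ref{quotient}
to representatives of their conjugacy classes, and use the resulting map. We
obtain a triple $(\G',\phi,S)$ whose obstructions are all trivial. Let
$M=\HH_0/\G'$.\\
\\
\textbf{Case 1:} $M$ is closed.\\

Here $\kappa$ is injective. By (G1), $S$ has no guts, and $\phi$ pulls back
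to a fibered class on $M^+$.\\
\\
\textbf{Case 2:} $M$ has boundary.\\

Here $S$ lies in the double $N'$ of $M^+$. The group $\pi_1N'$ acts on the
tree dual to the tori $\p M^+$, and $\kappa$ is injective on the vertex
stabilizers. So the gut groups act freely on this tree.

Kill the same finite-index normal subgroup of $\pi_1M^+$ in both halves of
$N'$. The resulting quotient $Q$ of $\pi_1N'$ is the group of a finite graph
of finite groups. So it is virtually free, and hence virtually RFRS. The
minimal subtree of a gut group contains only finitely many orbits of pairs of
adjacent edges. Since cusp groups are separable, we may choose the normal
subgroup so that no such pair, for any gut, is identified in the Bass--Serre
tree of $Q$. Then the minimal subtrees embed in that tree, so the gut groups
inject into $Q$.

Apply Lemma \ref{guts} to the quotient map $\rho:\pi_1N'\to Q$. By (G1), the
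new surface has no guts, so some class $m\phi\kappa+\psi\rho$ is fibered on a
finite cover of $N'$. Let $M'$ be a component of the preimage of one half
$M^+$. It is a hyperbolic piece bounded by incompressible tori, so the
restriction of this class to $M'$ is fibered (\cite[Theorem 4.2]{EN}). The
image of $\pi_1M'$ in $Q$ is finite, so $\psi\rho$ vanishes on $M'$. Thus
$\phi$ pulls back to a fibered class on $M'$.\\

In both cases, $\phi:\G'\to\Z$ is non-zero, and its kernel has a finitely
generated subgroup of finite index. By Stallings' theorem
(\cite[Chapter 11]{He}), $M$ fibers over the circle, with fiber group
$ker\,\phi$. This virtual fiber subgroup contains $F$, and the index is
infinite because $F$ is geometrically finite.
\end{proof}

\end{document}
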